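\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf\Large On isotropic Jacobi fields, orbit spaces and Ziller's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Riemannian manifolds whose conjugate points are entirely due to symmetry, in the sense that every Jacobi field with two zeros is the restriction of a Killing field. Symmetric spaces have this property. A conjecture proposed by Ziller in 1977 states that a naturally reductive space which has it is locally symmetric. We prove this conjecture, for all geodesic orbit spaces. We also prove, with no assumption of homogeneity, that a compact simply connected manifold has the property if and only if it is symmetric. Finally, a simply connected homogeneous manifold has it if and only if it is the product of a compact symmetric space and a space without conjugate points. The proofs rest on a description of the cut locus by the {\it orbit types} of the isotropy action, and on a Riccati inequality which continues through the conjugate points caused by isotropy.
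\end{abstract}

\section{Introduction}

In \cite{AD}, Albertini and D'Alessandro treat minimum time problems with a group of symmetries which fixes the initial point and does not act freely. They pass to the orbit space, which is stratified, and compare the isotropy group of a geodesic with that of its endpoint. Where the second group is larger, the geodesic can be moved with both ends fixed, and it is not optimal beyond that point. (For the Riemannian form of this principle see \cite{AKLM}, and for a converse under a curvature assumption see \cite{DS}.) Here we use the same comparison to determine the manifold itself. We ask when it accounts for all conjugate points, with their multiplicities, that is, when the following property holds.

\begin{quote}
{\bf (Z)} Every Jacobi field along a geodesic $\gamma$ which vanishes at two different times is the restriction to $\gamma$ of a Killing field.
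\end{quote}

The group $SU(2)$ illustrates the question. For the round metric, the isotropy group of the identity contains $SO(3)$. It fixes the antipode and moves every geodesic which leads there, and (Z) holds. If we change the length of the Hopf fibers, the connected isotropy group drops to $SO(2)$. It now fixes the fiber through the identity pointwise, so no Killing field can produce a conjugate point on that geodesic. Conjugate points occur on it nevertheless, because the distribution orthogonal to the fibers is not integrable. We shall see that this obstruction is general.

Bott and Samelson \cite{BS} proved that the isotropy action of a compact symmetric space is {\it variationally complete}, a property which contains (Z). The converse was first studied by Chavel \cite{Chavel}, for normal homogeneous spaces of rank one. Ziller \cite{Ziller} then proposed the following conjecture: {\it a naturally reductive space with property} (Z) {\it is locally symmetric}. It has been proved in dimension at most five by Gonz\'alez-D\'avila and Salazar \cite{GS}, for compact $3$-symmetric spaces by Gonz\'alez-D\'avila \cite{GD}, and for normal homogeneous spaces of rank one by Gonz\'alez-D\'avila and Naveira \cite{GN}. For a compact homogeneous space of nonnegative curvature, under the stronger assumption of variational completeness, the conclusion follows from the theorems of Lytchak and Thorbergsson \cite{LT} and of Heintze, Palais, Terng and Thorbergsson \cite{HPTT}; see also \cite{DDK}. To our knowledge, the general case has remained open. We prove the following.

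\begin{theorem}\label{main}
Let $M$ be a complete, simply connected Riemannian manifold.
\begin{enumerate}
\item If $M$ is a geodesic orbit space, in particular if it is naturally reductive, then it has property {\rm (Z)} if and only if it is symmetric.
\item If $M$ is compact, then it has property {\rm (Z)} if and only if it is symmetric.
\item If $M$ is homogeneous, then it has property {\rm (Z)} if and only if it is the Riemannian product of a compact symmetric space and a homogeneous space without conjugate points. Either factor may be a point.
\end{enumerate}
\end{theorem}

Part 1, applied to the universal cover, is Ziller's conjecture. In part 2, homogeneity is a conclusion and not an assumption.

Section \ref{Back} collects the definitions and the classical theorems that we use. In section \ref{Cut} we show that, under (Z), the cut locus can be read from the stratification by orbit types. In section \ref{Ric} we derive the Riccati inequality. Part 1 of Theorem \ref{main} is proved in section \ref{GO}, and parts 2 and 3 in section \ref{Gen}.

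\section{Background}\label{Back}

All Riemannian manifolds are connected and complete. We denote by $G$ the identity component of the isometry group of $M$, and by $K$ the identity component of the isotropy group $G_o$ of a point $o$. Their Lie algebras $\fg$ and $\fk$ consist of Killing fields. The group $K$ is compact.

\subsection{Jacobi fields and Killing fields}

On the space of Jacobi fields along a geodesic $\gamma:\RR\to M$, the expression
$$
\omega(I,J):=\la I'(t),J(t)\ra-\la I(t),J'(t)\ra
$$
does not depend on $t$ and is a symplectic form. Here the prime is the covariant derivative. The restriction of a Killing field to $\gamma$ is a Jacobi field, called {\bf isotropic}. Since the covariant differential of a Killing field is skew-symmetric,
\begin{equation}\label{omegaK}
\omega(X,Y)=\la [X,Y],\gamma'\ra \qquad \text{for } X,Y\in\fg .
\end{equation}
If $\gamma(0)=o$ and $\gamma'(0)=u$, the isotropic Jacobi fields with $J(0)=0$ are those for which $J'(0)$ lies in the tangent space $\fk\cdot u$ of the orbit $K\cdot u\subseteq T_oM$.

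\begin{proposition}\label{easy}
Property (Z) passes to the universal cover. A Riemannian product has it if and only if each factor has it. Manifolds without conjugate points and simply connected symmetric spaces have it.
\end{proposition}

\begin{proof}
Killing fields lift to covers. On a product, the Jacobi equation splits, Killing fields of a factor extend, and the tangential part of a Killing field along a factor is a Killing field of that factor. Without conjugate points, only the zero field vanishes twice. On a symmetric space, the Jacobi operator $w\mapsto -[[w,u],u]$ is parallel along $\gamma$. If $J$ vanishes at $0$ and at another time, then $J'(0)$ is a sum of eigenvectors with positive eigenvalues. It therefore lies in the range of this operator, which is contained in $\fk\cdot u$.
\end{proof}

This proves the `if' statements in Theorem \ref{main}.

\subsection{Homogeneous spaces}\label{Hom}

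Let $M=G/G_o$ be homogeneous. If $M$ is simply connected, then $G_o=K$. One says that $M$ is a {\bf geodesic orbit space} if every geodesic is an integral curve of a Killing field. This property passes to the universal cover and to Riemannian factors, by the argument just given.

One says that $M$ is {\bf naturally reductive} if, for some transitive group of isometries, the isotropy algebra has an invariant complement $\fm\simeq T_oM$ on which $\la[x,y]_\fm,z\ra$ is totally skew-symmetric. The geodesics through $o$ are then the curves $e^{tu}o$, $u\in\fm$, so that $M$ is a geodesic orbit space.

A special case is that of a {\bf normal} metric, induced on $\fm=\fk^\perp$ by an $Ad$-invariant inner product on $\fg$. Identify the tangent spaces along $e^{tu}o$ with $\fm$ by means of the isometries $e^{tu}$, and put
$$
T_u x:=[u,x]_\fm,\qquad R_u x:=-[u,[u,x]_\fk].
$$
The operator $T_u$ is skew-symmetric, and $R_u$ is symmetric with $\la R_ux,x\ra=|[u,x]_\fk|^2\geq0$. The covariant derivative along the geodesic is $\frac{d}{dt}+\frac12T_u$, and the Jacobi equation is (see \cite{Chavel}, \cite{Ziller})
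\begin{equation}\label{Jac}
\ddot X+T_u\dot X+R_uX=0 .
\end{equation}

Besides the de Rham decomposition, we use four classical theorems. In the first three, $M$ is simply connected and homogeneous.

\begin{itemize}
\item[(H1)] If $K$ acts irreducibly on $T_oM$ and $M$ is not compact, then $M$ is symmetric (\cite{Besse}, 7.46).
\item[(H2)] If $K$ is transitive on the unit sphere of $T_oM$, then $M$ is two-point homogeneous, and hence symmetric (see \cite{Szabo}).
\item[(H3)] If the holonomy group of $M$ is irreducible and not transitive on the unit sphere, then $M$ is symmetric (Berger's theorem, see \cite{Simons}).
\item[(H4)] Every compact subgroup of a connected Lie group $G$ lies in a maximal compact subgroup $L$, which is connected. Its Lie algebra $\fl$ has a complement $V=V_1\oplus\dots\oplus V_r$ in $\fg$, with each $V_i$ invariant under $Ad\,L$, such that $(v,l)\mapsto e^{v_1}\cdots e^{v_r}l$ is a diffeomorphism $V\times L\to G$ (\cite{Hochschild}, Theorem XV.3.1).
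\end{itemize}

\subsection{Orbit types}\label{Orb}

We recall some consequences of the slice theorem and of the principal orbit theorem \cite{Bredon}. Let a compact group act by isometries on a connected manifold. Two points have the same {\it type} if their isotropy groups are conjugate. The connected components of the sets of points of one type are the {\bf strata}. They form a locally finite family of submanifolds. The points of one particular type, called {\bf principal}, form an open dense set, and every isotropy group contains a conjugate of the principal one. The isotropy group of a principal point acts trivially on the normal space to its orbit.

For the action of $K$ on $M$, let $\Sigma$ be the closed set formed by the orbits whose dimension is not maximal, and let $M_0:=M\setminus\Sigma$. Let $z\in\Sigma$, and let $N_z$ be the normal space at $z$ to its stratum $Z$. The slice representation of $K_z$ is the sum of $N_z$ and a trivial representation. The identity component $K_z^0$ acts nontrivially on $N_z$, since otherwise all nearby orbits would have the dimension of $K\cdot z$. Hence {\it the strata in $\Sigma$ have codimension at least two}, and $M_0$ is connected. If $\dim N_z=2$, then $K_z^0$ is transitive on the circles about the origin of $N_z$. All points near $z$ and outside $Z$ then have the same type, which must be the principal one.

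The map $\exp:T_oM\to M$ is $K$-equivariant, so that
\begin{equation}\label{incl}
K_v\subseteq K_{\exp v}\qquad\text{for all }v\in T_oM .
\end{equation}
Since $\exp$ is a diffeomorphism near $0$, the actions on $T_oM$ and on $M$ have the same principal type. If $\exp v$ is principal, then $K_v$ also contains a conjugate of the compact group $K_{\exp v}$, and so (\ref{incl}) is an equality.

\section{Symmetries and the cut locus}\label{Cut}

In this section $M$ is simply connected, and we assume only that
\begin{equation}\label{weak}
\dim K_{\exp v}>\dim K_v\qquad\text{for every critical point $v$ of }\exp .
\end{equation}
This follows from (Z). Indeed, a nonzero Jacobi field along $\exp(tv)$ which vanishes at $t=0$ and $t=1$ is then given by an element of $\fk$ which fixes $\exp v$ and moves $v$.

\begin{proposition}\label{cover}
The map $\exp$ sends each connected component of $\exp^{-1}(M_0)$ diffeomorphically onto $M_0$.
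\end{proposition}

\begin{proof}
The dimension of $K_v$ is at least that of a principal isotropy group. By (\ref{weak}), all critical values of $\exp$ therefore lie in $\Sigma$, and $\exp:\exp^{-1}(M_0)\to M_0$ is a local diffeomorphism. Let $c$ be a $C^1$ path in $M_0$, and let $v(s)$, $0\leq s<a$, be a partial lift. By the Gauss lemma, $|v(s)|$ is at most $|v(0)|$ plus the length of $c$. So $v(s)$ has an accumulation point as $s\to a$. This point lies over $c(a)\in M_0$, and the lift continues through it. Thus paths can be lifted, and the map is a covering.

It remains to show that the monodromy is trivial. A smooth loop in $M_0$ bounds a disc in $M$, which we can take transverse to all strata in $\Sigma$. The disc meets $\Sigma$ in finitely many points, all on strata of codimension two. Hence $\pi_1(M_0)$ is generated by loops which are freely homotopic to small circles normal to such strata. By subsection \ref{Orb}, such a circle has the form $s\mapsto k(s)y$, where $y$ is principal and $k$ is a path in $K$ with $k(0)=1$ and $k(1)\in K_y$. Its lift from any $v\in\exp^{-1}(y)$ is $s\mapsto k(s)v$. This lift is closed, because $K_v=K_y$.
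\end{proof}

Let $D$ be the open, star-shaped set of those $v\in T_oM$ for which the segment $[0,v]$ contains no critical point of $\exp$. Call a stratum {\bf adjacent} if its closure contains $o$. The first assertion below extends Crittenden's theorem on symmetric spaces \cite{Crittenden}.

\begin{theorem}\label{cutlocus}
Assume that $M$ is simply connected and satisfies (\ref{weak}). Then every geodesic from $o$ is minimizing up to its first conjugate point. The map $\exp$ is a diffeomorphism of $D$ onto the union of the adjacent strata, and the cut locus of $o$ is the union of the remaining strata.
\end{theorem}

\begin{proof}
The set $D_0:=D\cap\exp^{-1}(M_0)$ is obtained from $D$ by removing a closed, locally finite union of submanifolds of codimension at least two. It is therefore connected and dense in $D$, and $\exp$ is injective on it by Proposition \ref{cover}. Let $v\in D_0$, and let $w$ give a minimizing geodesic to $\exp v$. This geodesic has no conjugate point before its endpoint, and the endpoint is not a critical value. So $w\in D_0$, and $w=v$. By continuity, every $v\in D$ gives a minimizing geodesic. Thus the cut time equals the first conjugate time in every direction, and $\exp$ maps $D$ diffeomorphically onto the complement of the cut locus. In particular, $K_v=K_{\exp v}$ for $v\in D$.

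Let $Z$ be a stratum. The set $Z\cap\exp D$ is open in $Z$, and we claim that it is closed in $Z$. Suppose that $v_n\in D$, $\exp v_n\in Z$, and $\exp v_n\to z\in Z$. A subsequence of $v_n$ converges to a vector $v$ which gives a minimizing geodesic to $z$. By upper semicontinuity, $\dim K_v\geq\dim K_{v_n}=\dim K_z$. By (\ref{weak}), $v$ is not critical, so $v\in D$, as claimed.

Hence each stratum lies either in $\exp D$ or in the cut locus. An adjacent stratum meets the neighborhood $\exp D$ of $o$, and so lies in it. Conversely, if $v\in D$, then the points $\exp(tv)$, $0<t\leq1$, all have the isotropy group $K_v$. They lie in one stratum, which is adjacent.
\end{proof}

\begin{corollary}\label{homog}
A compact, simply connected manifold with property (Z) is homogeneous.
\end{corollary}

\begin{proof}
Choose $o$ principal for the action of the compact group $G$. If $G$ is not transitive, there is a unit vector $u$ normal to $G\cdot o$, and it is fixed by $K$. Then $K_{tu}=K$, so by (\ref{weak}) no vector $tu$ is critical. By Theorem \ref{cutlocus}, the geodesic $\exp(tu)$ is minimizing for all $t>0$. This contradicts compactness.
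\end{proof}

\section{The reduced Riccati inequality}\label{Ric}

The Riccati equation of the geodesics from $o$ has a pole at every conjugate point. We show that the poles disappear when it is tested on Jacobi fields which are $\omega$-orthogonal to the fields that cause them. The construction is close to Wilking's transversal Jacobi equation \cite{Wilking}, and its use for bounded fields goes back to the arguments of Hopf and Green for manifolds without conjugate points \cite{Green}. We give a direct proof of what we need.

Fix a geodesic $\gamma$ with $\gamma(0)=o$. Let $\Lambda$ be the space of Jacobi fields which vanish at $0$; the form $\omega$ is zero on $\Lambda$. Let $\mathcal A$ be the space of Jacobi fields $J$ such that $\omega(J,X)=0$ for every $X\in\Lambda$ which vanishes at some $t\neq0$. {\it Under} (Z), {\it $\mathcal A$ contains every Jacobi field which is $\omega$-orthogonal to $\fk$.} If $t\neq0$ is not a conjugate time, denote by $J_t$ the element of $\Lambda$ with $J_t(t)=J(t)$.

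\begin{proposition}\label{smooth}
For $J\in\mathcal A$, the map $t\mapsto J_t\in\Lambda$ extends smoothly to $\RR\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $t_0\neq0$ be a conjugate time. Choose a basis $X_1,\dots,X_n$ of $\Lambda$ such that $X_1,\dots,X_p$ span the fields which vanish at $t_0$. For $i\leq p<j$ we have $\la X_i'(t_0),X_j(t_0)\ra=\omega(X_i,X_j)=0$. So the vectors $X_i'(t_0)$ and the vectors $X_j(t_0)$ are bases of two orthogonal complementary subspaces. Therefore
\begin{equation}\label{frame}
\frac{X_1(t)}{t-t_0},\ \dots,\ \frac{X_p(t)}{t-t_0},\ X_{p+1}(t),\ \dots,\ X_n(t)
\end{equation}
is a smooth frame near $t_0$. For $i\leq p$ we also have $\la X_i'(t_0),J(t_0)\ra=\omega(X_i,J)=0$. Hence the first $p$ coordinates of $J(t)$ in the frame (\ref{frame}) vanish at $t_0$. It follows that $J(t)=\sum_i a_i(t)X_i(t)$ with smooth functions $a_i$, and $J_t=\sum_ia_i(t)X_i$.
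\end{proof}

For $I,J\in\mathcal A$ and $t\neq 0$, we can thus define the smooth function
\begin{equation}\label{defb}
b_t(I,J):=\omega(I_t-I,J)=\la e_t(I),J(t)\ra,\qquad e_t(I):=(I_t-I)'(t).
\end{equation}

\begin{proposition}\label{bounded}
If $I,J\in\mathcal A$ are bounded on $[0,\infty)$, then $\omega(I,J)=0$, and $b_t(J,J)\geq0$ for all $t>0$.
\end{proposition}

\begin{proof}
Differentiating the identity $(I_t-I)(t)=0$ gives $(\partial_tI_t)(t)=-e_t(I)$. Since $\partial_tI_t$ and $J_t$ lie in $\Lambda$, and $J-J_t$ vanishes at $t$,
\begin{equation}\label{db}
\frac{d}{dt}\,b_t(I,J)=\omega(\partial_tI_t,J-J_t)=-\la e_t(I),e_t(J)\ra .
\end{equation}
Moreover $\omega(I_t-I,J_t-J)=0$, because both fields vanish at $t$. Together with $\omega(I_t,J_t)=0$, this gives $\omega(I_t,J)-\omega(J_t,I)=\omega(I,J)$, that is,
\begin{equation}\label{skew}
b_t(I,J)-b_t(J,I)=-\omega(I,J).
\end{equation}
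Let $|I|,|J|\leq C$ on $[0,\infty)$. Put $\beta(t):=b_t(I,I)+b_t(J,J)$ and $w:=|\omega(I,J)|$. By (\ref{defb}), (\ref{db}) and (\ref{skew}), for $t>0$,
$$
\dot\beta\leq-\frac{b_t(I,I)^2+b_t(I,J)^2+b_t(J,I)^2+b_t(J,J)^2}{2C^2}\leq-\frac{\beta^2+w^2}{4C^2}.
$$
If $w>0$, the bounded function $\arctan(\beta/w)$ has derivative at most $-w/(4C^2)$ on $(0,\infty)$, which is impossible. So $w=0$. Likewise, $b:=b_t(J,J)$ satisfies $\dot b\leq-b^2/C^2$. If it were negative at some $t>0$, it would tend to $-\infty$ in finite time.
\end{proof}

\begin{corollary}\label{subalg}
Assume (Z). Let $\fd\subseteq\fg$ be a subspace with $[\fk,\fd]\subseteq\fd$, and let $u\in T_oM$ be orthogonal to $X(o)$ for all $X\in\fd$. If the geodesic $\exp(tu)$ stays in a compact set, then $u$ is orthogonal to $[X,Y](o)$ for all $X,Y\in\fd$.
\end{corollary}

\begin{proof}
By (\ref{omegaK}), the fields in $\fd$ are $\omega$-orthogonal to $\fk$ along this geodesic, so they belong to $\mathcal A$. They are bounded along it. Apply Proposition \ref{bounded} and (\ref{omegaK}).
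\end{proof}

\section{Geodesic orbit spaces}\label{GO}

We now prove part 1 of Theorem \ref{main}. The de Rham factors of $M$ inherit both hypotheses, and the Euclidean factor is symmetric. So in this section $M$ is a simply connected, de Rham irreducible geodesic orbit space with property (Z), of dimension at least two.

\subsection{Irreducibility of the isotropy representation}

Killing fields need not be bounded along the geodesics of $M$. The first integrals of the geodesic flow provide other Jacobi fields which are.

\begin{proposition}\label{irred}
The group $K$ acts irreducibly on $T_oM$.
\end{proposition}

\begin{proof}
An orthogonal $K$-invariant splitting of $T_oM$ extends to a $G$-invariant splitting $TM=\mathcal D_1\oplus\mathcal D_2$. Let $P$ be the orthogonal projection onto $\mathcal D_2$. It suffices to prove that $\nabla P=0$.

Every geodesic $\gamma$ is an orbit of a one-parameter subgroup of $G$, so $|P\gamma'|$ is constant. In particular, a geodesic tangent to $\mathcal D_2$ at one point remains so, whence
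\begin{equation}\label{alt}
(\nabla_cP)c=0\qquad\text{for }c\in\mathcal D_2 .
\end{equation}
Now let $\gamma(0)=o$ and $\gamma'(0)=u\in\mathcal D_1$, so that $P\gamma'=0$. If $X$ is the Jacobi field of a variation $\gamma_s$ of $\gamma$ through geodesics, put
$$
\delta X:=\nabla_s(P\gamma_s')|_{s=0}=PX'+(\nabla_XP)\gamma'.
$$
Then $|\delta X(t)|^2=\frac12\partial_s^2|P\gamma_s'(t)|^2\big|_{s=0}$ does not depend on $t$. If $X$ is a Killing field, its flow preserves $\mathcal D_1$, and $\delta X=0$.

For $c\in\mathcal D_2$ at $o$, define the Jacobi field $J^c$ by requiring
\begin{equation}\label{Jc}
\omega(X,J^c)=\la\delta X(0),c\ra\qquad\text{for all Jacobi fields }X .
\end{equation}
It is $\omega$-orthogonal to all Killing fields, so $J^c\in\mathcal A$. It is also bounded. Indeed, given $t$, take $X(t)=0$ and $X'(t)=J^c(t)$ in (\ref{Jc}). Then
$$
|J^c(t)|^2\leq|c|\,|\delta X(0)|=|c|\,|\delta X(t)|\leq|c|\,|J^c(t)| .
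$$
Evaluating (\ref{Jc}) at $t=0$ gives $J^c(0)=c$ and $\la(J^c)'(0),x\ra=-\la u,(\nabla_xP)c\ra$ for all $x\in T_oM$. By Proposition \ref{bounded} and (\ref{alt}), for $c,d\in\mathcal D_2$,
$$
0=\omega(J^c,J^d)=\la u,(\nabla_cP)d-(\nabla_dP)c\ra=2\la u,(\nabla_cP)d\ra .
$$
The operator $\nabla_cP$ is symmetric and maps each of $\mathcal D_1$, $\mathcal D_2$ into the other. Since $u\in\mathcal D_1$ and $d\in\mathcal D_2$ are arbitrary, $\nabla_cP=0$ for $c\in\mathcal D_2$. Exchanging the two distributions, we obtain $\nabla P=0$ at $o$, and hence everywhere.
\end{proof}

\subsection{The isotropy irreducible case}

By Proposition \ref{irred} and (H1), we may assume that $M$, and hence $G$, is compact. By Schur's lemma the metric is then normal, and we use the notation of subsection \ref{Hom}.

\begin{proposition}\label{torsion}
If $u,c\in\fm$ and $c$ is orthogonal to $[\fk,u]$, then $[u,c]_\fm=0$.
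\end{proposition}

\begin{proof}
Write $T=T_u$ and $R=R_u$. The assumption says that $[u,c]_\fk=0$. So $Rc=0$, and the constant $c$ is a bounded solution of (\ref{Jac}). For $X\in\Lambda$ we have $\omega(X,c)=\la\dot X(0),c\ra$, which vanishes if $X$ is isotropic. Thus $c\in\mathcal A$.

Let $E(t)$ be the matrix solution of (\ref{Jac}) with $E(0)=0$ and $\dot E(0)={\bf 1}$. It is an entire function of $t$, and
$$
b(t):=b_t(c,c)=\la E(t)^{-1}c,c\ra
$$
is meromorphic on $\CC$. By Propositions \ref{smooth} and \ref{bounded}, $b$ has no real pole other than $0$, and $b(t)\geq0$ for $t>0$. From $E(t)=t{\bf 1}-\frac{t^2}{2}T+\frac{t^3}{6}(T^2-R)+O(t^4)$ we get $tE(t)^{-1}={\bf 1}+\frac t2T+\frac{t^2}{12}(T^2+2R)+O(t^3)$, and so
\begin{equation}\label{taylor}
g(t):=\frac{|c|^2}{t}-b(t)=\frac{|Tc|^2}{12}\,t+O(t^2).
\end{equation}

Now let $t$ be nonreal, and extend $\la\cdot,\cdot\ra$ to a Hermitian product, linear in the first argument. For smooth $Y:[0,1]\to\fm\otimes\CC$ with $Y(0)=Y(1)=0$, put $\mathcal L_tY:=-t^{-1}\ddot Y-T\dot Y-tRY$. Integration by parts shows that $\int_0^1\la T\dot Y,Y\ra$ is real and that
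\begin{equation}\label{imag}
\operatorname{Im}\int_0^1\la\mathcal L_tY,Y\ra\,ds=-\operatorname{Im}t\int_0^1\Big(\frac{|\dot Y|^2}{|t|^2}+\la RY,Y\ra\Big)ds .
\end{equation}
If $E(t)w=0$, then $Y(s)=E(st)w$ satisfies $\mathcal L_tY=0$. Since $R\geq0$, (\ref{imag}) gives $Y=0$, and so $w=0$. Thus $E(t)$ is invertible off the real axis, and $g$ is entire.

Next put $X(\tau):=E(\tau)E(t)^{-1}c$ and $Y(s):=X(st)-sc$. Then $Y(0)=Y(1)=0$ and $\mathcal L_tY=Tc$. By (\ref{Jac}) and $Rc=0$, the function $\la\dot X+TX,c\ra$ is constant, and its value at $0$ is $b(t)$. Its average over the points $\tau=st$, $0\leq s\leq1$, is $|c|^2/t-\int_0^1\la Y,Tc\ra\,ds$. Hence
$$
g(t)=\int_0^1\la Y,Tc\ra\,ds=\int_0^1\la Y,\mathcal L_tY\ra\,ds .
$$
By (\ref{imag}), $\operatorname{Im}g\geq0$ in the upper half-plane. An entire function with this property which is real on $\RR$ is affine, since the measure in its Herglotz representation vanishes. So the remainder in (\ref{taylor}) is zero, and
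$$
0\leq b(t)=\frac{|c|^2}{t}-\frac{|Tc|^2}{12}\,t\qquad\text{for all }t>0 .
$$
Therefore $Tc=0$.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{main}]
Let $f$ be a homogeneous $K$-invariant polynomial on $\fm$. It defines a $G$-invariant symmetric tensor field on $M$. Its gradient $c$ at a point $u\in\fm$ is orthogonal to $[\fk,u]$. By Proposition \ref{torsion},
$$
df_u(T_xu)=\la c,[x,u]_\fm\ra=\la[u,c]_\fm,x\ra=0\qquad\text{for all }x,u\in\fm .
$$
Parallel transport along $e^{tx}o$ is given by $e^{-tT_x/2}$, and so it preserves $f$. Hence the tensor field is parallel, and $f$ is invariant under the holonomy group.

If $K$ is transitive on the unit sphere, then $M$ is symmetric by (H2). Otherwise, since invariant polynomials separate the orbits of a compact group, some $f$ is not constant on the unit sphere. The holonomy group is then not transitive on it, and $M$ is symmetric by (H3).
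\end{proof}

\begin{corollary}[Ziller's conjecture]
A naturally reductive space in which every Jacobi field with two zeros is isotropic is locally symmetric.
\end{corollary}

\begin{proof}
Its universal cover is a geodesic orbit space with property (Z).
\end{proof}

We have allowed all Killing fields in (Z). The corollary holds a fortiori if only those of a given transitive group are allowed.

\section{Compact manifolds and homogeneous manifolds}\label{Gen}

\subsection{The compact case}

\begin{proof}[Proof of part 2 of Theorem \ref{main}]
Let $M$ be compact and simply connected, with property (Z). By Corollary \ref{homog}, $M=G/K$ with $G$ compact. By part 1, it suffices to show that $M$ is naturally reductive.

Let $\fd$ be a $K$-invariant subspace of $\fg$ which contains $\fk$. Corollary \ref{subalg}, applied to all $u$ orthogonal to the values of $\fd$ at $o$, shows that $\fd$ is a subalgebra. Choose an $Ad$-invariant inner product $B$ on $\fg$, and split the $B$-orthogonal complement $\fm$ of $\fk$ into $B$-orthogonal irreducible $K$-modules $\fm_i$. Then all the spaces $\fk+\fm_i$ and $\fk+\fm_i+\fm_j$ are subalgebras.

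Let $i\neq j$. By the invariance of $B$, the space $[\fm_i,\fm_j]$ is $B$-orthogonal to $\fk$, because $[\fk,\fm_i]\subseteq\fm_i$. It is $B$-orthogonal to $\fm_i$, because $[\fm_i,\fm_i]\subseteq\fk+\fm_i$, and likewise to $\fm_j$. Since it lies in $\fk+\fm_i+\fm_j$, we conclude that
\begin{equation}\label{commute}
[\fm_i,\fm_j]=0\qquad\text{for }i\neq j .
\end{equation}
In particular the trivial modules $\fm_i$, which are lines, are central in $\fg$.

Let $\fm_i$ be nontrivial. The identity $B([A,x],y)=B(A,[x,y]_\fk)$, for $A\in\fk$, shows that there are $x,y\in\fm_i$ with $A:=[x,y]_\fk\neq0$, and that this $A$ acts nontrivially on $\fm_i$. By (\ref{commute}) and the Jacobi identity, $A=[x,y]-[x,y]_\fm$ acts trivially on every other $\fm_j$. So $\fm_i$ is not equivalent to any other summand. By Schur's lemma, it is orthogonal to them in the metric of $M$, and this metric is a multiple of $B$ on $\fm_i$. Together with (\ref{commute}) and $[\fm_i,\fm_i]_\fm\subseteq\fm_i$, this shows that $\la[x,y]_\fm,z\ra$ is totally skew-symmetric.
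\end{proof}

\subsection{Structure of the isotropy action in the homogeneous case}

Let now $M=G/K$ be any simply connected homogeneous space with property (Z). Choose $L\supseteq K$ and $V$ as in (H4), and put $F:=L\cdot o=L/K$. The map $(v,y)\mapsto e^{v_1}\cdots e^{v_r}y$ is a diffeomorphism
\begin{equation}\label{model}
V\times F\longrightarrow M,
\end{equation}
which is equivariant for the diagonal action of $L$. The strata of the $K$-action are visible in this model. By Theorem \ref{cutlocus} so is the cut locus, and this restricts the pair $(L,K)$.

\begin{proposition}\label{orbits}
For every $v\in V$, the group $K_v$ fixes no nonzero vector of $T_oF$. Moreover, $K$ and $L$ have the same orbits in $V$.
\end{proposition}

\begin{proof}
Put $S:=K_v$. Let $\Phi$ be the connected component containing $o$ of the fixed point set of $S$ in $F$. It is a closed manifold, and $T_o\Phi$ is the space of $S$-fixed vectors in $T_oF$. In the model (\ref{model}), all points $(tv,y)$ with $t>0$ and $y\in\Phi$ have isotropy group $S$ in $K$. They form a connected set with $o$ in its closure, so they lie in an adjacent stratum. By Theorem \ref{cutlocus}, $\{v\}\times\Phi$ is contained in the set $U$ of $S$-fixed points of $\exp D$.

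The set $U$ is diffeomorphic to the intersection of $D$ with a linear subspace, so it is contractible. Since it is connected and contains $o$, the projection to $F$ maps it into $\Phi$. The identity map of $\Phi$ thus factors as $\Phi\to\{v\}\times\Phi\subseteq U\to\Phi$, and it is null-homotopic. A closed manifold of positive dimension has a nonzero fundamental class modulo $2$. So $\Phi$ is a point, which is the first assertion.

Next, let $y=l\cdot o$, with $l\in L$, be a principal point for the action of $L_v$ on $F$. Its isotropy group in $L_v$ is $lK_{w}l^{-1}$, where $w=l^{-1}\cdot v$, and this group fixes the normal space to the orbit of $y$ in $F$. By the first assertion, applied to $w$, that normal space is zero. So $L_v$ is transitive on $F$. Hence $L=L_vK=KL_v$, and $L\cdot v=K\cdot v$.
\end{proof}

\begin{proof}[Proof of part 3 of Theorem \ref{main}]
If $F$ is a point, then by (\ref{model}) the action of $K$ on $M$ is equivalent to a linear one. All strata are then adjacent, so the cut locus is empty and $M$ has no conjugate points.

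Suppose that $\dim F>0$. Evaluating Killing fields at $o$, write $T_oM=V\oplus T_oF$. The orthogonal projection of $v\in V$ to $T_oF$ is fixed by $K_v$, so it is zero by Proposition \ref{orbits}. Thus the sum is orthogonal. The norm which the metric induces on $V$ is $K$-invariant, and by the same proposition it is $L$-invariant.

For Killing fields $X$ and $Y$ one has $\la\nabla_XX,Y\ra=-\frac12Y|X|^2=\la[X,Y],X\ra$. If $X\in V$ and $Y\in\fl$, then $[X,Y]\in V$, and the two facts just proved give
\begin{equation}\label{tg}
\la\nabla_YY,X\ra(o)=0,\qquad\la\nabla_XX,Y\ra(o)=0 .
\end{equation}
By the first equality, the orbit $F$ is totally geodesic. So geodesics tangent to $F$ stay in a compact set. Corollary \ref{subalg}, applied to $\fd=\fk+V$ and to all $u\in T_oF$, shows that $\fk+V$ is a subalgebra. Let $N$ be the orbit of $o$ under the corresponding connected subgroup. Its tangent space at $o$ is $V$, and it is totally geodesic by the second equality in (\ref{tg}).

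The $G$-invariant distributions defined by $T_oF$ and $V$ are orthogonal and complementary, and the translates of $F$ and $N$ are totally geodesic integral manifolds for them. They are therefore parallel, and $M=F\times N$ by de Rham's theorem. Both factors are simply connected and homogeneous, and have property (Z). The factor $F$ is symmetric by part 2. Since $\dim N<\dim M$, induction on the dimension concludes the proof.
\end{proof}

\subsection{The optimal synthesis}

Theorems \ref{main} and \ref{cutlocus} give all minimizing geodesics in a simply connected homogeneous space with property (Z). Write $M=F\times N$ as in part 3 of Theorem \ref{main}, and consider the geodesic with initial velocity $(u_1,u_2)$. If $u_1=0$, it is minimizing for all time. Otherwise it is minimizing exactly until the time $\pi/\sqrt\lambda$, where $\lambda$ is the largest eigenvalue of the Jacobi operator of $F$ at $u_1$. This is also the first positive time at which the isotropy group of its endpoint becomes larger than that of the geodesic.

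\begin{remark}
Homogeneity cannot be omitted from part 3. Consider $\RR\times S^n$, $n\geq2$, with the metric $dr^2+\cosh^2\!r\;g_{S^n}$. Radial geodesics have no conjugate points, since the radial curvatures are $-1$. Every other geodesic lies in a totally geodesic cylinder of curvature $-1$, so a Jacobi field with two zeros is normal to that cylinder. The normal Jacobi fields which vanish at a given point form a space of dimension $n-1$, and all of them come from the rotations fixing that point. Thus (Z) holds, although the metric is not a product of the kind described in part 3.
\end{remark}

\begin{remark}
Theorem \ref{cutlocus}, Corollary \ref{homog} and Proposition \ref{orbits} use only condition (\ref{weak}). It asks that each conjugate point carry at least one nonzero isotropic Jacobi field vanishing at both ends, with no requirement on multiplicities. We do not know whether this weaker condition, imposed at every point, can replace (Z) in Theorem \ref{main}.
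\end{remark}

\end{document}
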